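\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathbf M}
\newcommand{\bk}{{\boldsymbol k}}
\newcommand{\bj}{{\boldsymbol j}}
\newcommand{\f}{{\boldsymbol f}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\DeclareMathOperator{\ord}{ord}

\title{Diophantine exponents of Mahler values in independent bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
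Adamczewski and Faverjon proved that transcendental values of Mahler functions are algebraically independent when the bases, or the algebraic points, are multiplicatively independent. We prove a quantitative form of their theorem: Diophantine exponents are submultiplicative across independent bases and points, with no loss at all at the points $1/b$. This yields exact exponents. For instance, multilinear forms in Thue--Morse numbers written in pairwise independent bases have exactly the Dirichlet exponent, and the sum of the binary Thue--Morse number and any number automatic in base ten has irrationality exponent $2$. For any finite family of Mahler values, with arbitrary bases and points, we deduce an algebraic independence measure whose exponent has the optimal order of growth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Numbers produced by finite automata in unrelated bases should know nothing about each other. Algebraic independence is one way to make this principle precise. Diophantine approximation suggests a more demanding one: a polynomial in such numbers should never be much smaller than the behaviour of each number, taken separately, allows. We prove a statement of this second kind for all values of Mahler functions.

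Let $\K\subset\C$ be a number field and $q\ge2$ an integer. A series $f\in\K[[z]]$ is a \emph{$q$-Mahler function} if $f(z),f(z^q),f(z^{q^2}),\ldots$ are linearly dependent over $\K(z)$. It is then meromorphic in the unit disc. For $\alpha\in\K$ with $0<|\alpha|<1$, the values at $\alpha$ of the $q$-Mahler functions without a pole there form a $\K$-algebra $\M_{q,\alpha}$. We call its elements \emph{Mahler values}. Two pairs $(q,\alpha)$ and $(q',\alpha')$ are \emph{equivalent} if $q,q'$ are multiplicatively dependent and so are $\alpha,\alpha'$.

By \cite[Theorem 1.1]{AF}, transcendental numbers $\xi_i\in\M_{q_i,\alpha_i}$ are algebraically independent if the $\alpha_i$ are multiplicatively independent, or if the $q_i$ are pairwise so. Pairwise independent points were treated in \cite{AFadd}. Most recently, the algebras attached to inequivalent pairs were shown to be linearly disjoint \cite{AFdis}. All these results are qualitative.

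Normalize the absolute values of $\K$ so that $H(x)=\prod_v\|x\|_v$ is the absolute Weil height, where $\|\cdot\|_v$ is the maximum norm. Let $v_0$ be the place given by $\K\subset\C$, and extend $|\cdot|_{v_0}$ to $\C$. For a complex matrix $\Theta$ with $M$ columns, let $\omega(\Theta)\in[1,\infty]$ be the infimum of the $\omega\ge1$ for which there is $C>0$ with
\[
\|\Theta x\|_{v_0}\ge C\,\|x\|_{v_0}H(x)^{-\omega}\qquad\text{for all nonzero }x\in\K^M.
\]
For a finite-dimensional $\K$-space $V\subset\C$, let $\omega(V)$ be the exponent of a row formed by a basis of $V$. When $\K=\Q$ and $V\subset\mathbb R$, Dirichlet's theorem gives $\omega(V)\ge\dim V$, and $\omega(\Q+\Q\xi)$ is the irrationality exponent of an irrational number $\xi$. Finally, set
\[
\kappa(\alpha)=\frac{\log H(\alpha)}{-\log|\alpha|_{v_0}}\ge1 .
\]
Thus $\kappa(1/b)=1$ when $\K=\Q$ and $b\ge2$ is an integer.

\begin{thm}\label{thm:main}
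Let $(q_1,\alpha_1),\ldots,(q_r,\alpha_r)$ be pairwise inequivalent, and let $V_i$ be a nonzero finite-dimensional $\K$-subspace of $\M_{q_i,\alpha_i}$. Then the space $V_1\cdots V_r$ spanned by the products has dimension $\prod_i\dim V_i$, and
\[
\omega(V_1\cdots V_r)\le\prod_{i=1}^r\kappa(\alpha_i)\,\omega(V_i)<\infty .
\]
\end{thm}

The assertion about the dimension is the linear disjointness theorem of \cite{AFdis}, of which we obtain a new proof. The inequality is the main point. For $\K=\Q$ and $\alpha_i=1/b_i$, it is an equality whenever each $V_i$ has the Dirichlet exponent. Examples are given in the appendix. It also leads to a measure in which nothing is assumed about the bases, the points or the functions.

\begin{thm}\label{thm:measure}
Let $\bxi$ be a finite tuple of Mahler values, attached to arbitrary pairs $(q,\alpha)$, and let $t$ be the transcendence degree of $\Q(\bxi)$. There is $c>0$ and, for every $d\ge1$, there is $C(d)>0$, such that every integer polynomial $P$ of degree at most $d$ satisfies
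\[
P(\bxi)=0\qquad\text{or}\qquad |P(\bxi)|\ge C(d)\,H(P)^{-c\,d^{\,t}} .
\]
\end{thm}

Here $H(P)$ is the largest modulus of a coefficient of $P$. By the box principle, $d^{\,t}$ cannot be replaced by a function of smaller order. In the situation of \cite[Theorem 1.1]{AF}, the proof gives the exponent $c\,d_1\cdots d_r$ for polynomials of degree at most $d_i$ in the $i$th variable.

Three obstacles stand in the way of these results.
\begin{itemize}
\item[(i)] With $r$ variables, the classical auxiliary function vanishes to an order that grows only like $d^{\,t/r}$. Moreover, elimination theory loses constant factors, and Theorem \ref{thm:main} allows none.
\item[(ii)] The space $V_i$ need not come from a full Mahler system. Iterating the system then carries it to a subspace that keeps moving.
\item[(iii)] The iterated matrices of the $r$ systems may satisfy algebraic relations with one another, and we have no description of these relations.
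\end{itemize}

\subsection*{Organization of the paper}
Section \ref{sec:matrices} states a product theorem for matrices, from which the other results derive, and discusses earlier work. Section \ref{sec:notation} fixes notation, and Section \ref{sec:subspace} gathers what we need from the subspace theorem. The relations in (iii) are studied in Section \ref{sec:relations}. Section \ref{sec:transfer} turns rational approximations into formal ones. The product theorem is proved in Section \ref{sec:product}, and Theorems \ref{thm:main} and \ref{thm:measure} in Section \ref{sec:final}. The appendix concerns automatic numbers.

\section{Matrices of Mahler values}\label{sec:matrices}

\subsection{The product theorem}
Given pairs $(q_1,\alpha_1),\ldots,(q_r,\alpha_r)$, we divide the indices into \emph{classes}: $i$ and $j$ are in the same class when $q_i$ and $q_j$ are multiplicatively dependent.

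\begin{defi}\label{def:ordered}
The pairs are \emph{well ordered} if there are real numbers $\theta_1<\cdots<\theta_r$ and, for each class $c$, a homomorphism $\phi_c:\K^\times\to\mathbb R$ such that $\phi_c(\alpha_i)=-\theta_i\log|\alpha_i|_{v_0}$ for all $i\in c$.
\end{defi}

If the points within each class are multiplicatively independent, as under either hypothesis of \cite[Theorem 1.1]{AF}, every numbering is well ordered. If the pairs are only pairwise inequivalent, a generic choice of the $\phi_c$ makes the $\theta_i$ distinct, so that some numbering is well ordered.

\begin{thm}[Product]\label{thm:product}
Let $(q_1,\alpha_1),\ldots,(q_r,\alpha_r)$ be well ordered. Let $\Theta_i$ be a matrix with entries in $\M_{q_i,\alpha_i}$, the sizes being such that $\Theta_r\cdots\Theta_1$ is defined. Then
\[
\omega(\Theta_r\cdots\Theta_1)\le\prod_{i=1}^r\kappa(\alpha_i)\,\omega(\Theta_i).
\]
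\end{thm}

\subsection{Comparison with earlier results}
For a single pair, Becker \cite{Be} and Nishioka \cite{Ni} obtained the exponent $O(d^m)$ for $m$ algebraically independent functions forming a Mahler system, at a regular point. Adamczewski and Faverjon \cite{AFliou} treat arbitrary elements of one algebra $\M_{q,\alpha}$. Their exponent is $O(d^\tau)$, where $\tau\ge t$ is the transcendence degree of the field generated by the functions and all their iterates. We know of no measure in the literature for arbitrary Mahler functions attached to several inequivalent pairs.

Our results have limits. The constant $C(d)$ is ineffective, whereas \cite{Ni,AFliou} give its dependence on $d$. We do not determine the best constant $c$ in Theorem \ref{thm:measure}. Nor do we prove that theorem for arbitrary tuples in the field generated by all Mahler values, although the appendix treats sums and products.

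\subsection{Main new ingredients}
We use neither the lifting theorem nor the purity theorems of \cite{AF}. We apply the subspace theorem to a rational approximation multiplied by many monomials in the $S$-units $\alpha_i^{q_i^k}$. This device comes from Corvaja and Zannier \cite{CZ}, and Lemma \ref{lem:two}(b) is akin to the bounds for greatest common divisors in \cite{CZgcd,Le}. The entries of the iterated matrices are treated as coefficients of small height, by the dimension count familiar from moving target theorems \cite{RV}. The ideal of relations among these entries is central in \cite{AF}.

What is new is a bound for these relations that is uniform in the scale (Proposition \ref{prop:bounded}), a transference theorem without loss (Theorem \ref{thm:transfer}), and a Newton polygon argument that deals with the $r$ factors one at a time (Lemma \ref{lem:step}). Separating functions of non-proportional monomials is an idea of Loxton and van der Poorten, used in qualitative form in \cite{AFadd}.

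\section{Notation}\label{sec:notation}

\subsection{Reduction to regular systems}
The following lemma is a variant of standard reductions.

\begin{lem}\label{lem:normal}
Let $\alpha=\zeta\beta^a$, where $\zeta,\beta\in\K$, $\zeta$ is a root of unity and $a\ge1$. Let $E\subset\M_{q,\alpha}$ be finite. There are a power $q'$ of $q$, a vector $\f\in\K[[z]]^m$ converging in a neighbourhood of $|z|\le|\beta|$, and a matrix $A\in{\rm GL}_m(\K(z))$ defined and invertible for $0<|z|\le|\beta|$, such that $\f(z)=A(z)\f(z^{q'})$ and $E$ lies in the $\K$-span of the coordinates of $\f(\beta)$.
\end{lem}

\begin{proof}
The functions giving $E$ are $\K(z)$-linear combinations of the coordinates of a vector $\boldsymbol h$ of convergent series with $\boldsymbol h(z)=B(z)\boldsymbol h(z^q)$ and $B$ invertible. Choose $k$ so large that $\boldsymbol h$ converges and $B$ is defined and invertible for $0<|z|\le2|\alpha|^{q^k}$, and that $\zeta'=\zeta^{q^k}$ has order prime to $q$. Express the functions in terms of $\boldsymbol h(z^{q^k})$ and expand at $\alpha$. This shows that $E$ lies in the span of the coordinates of finitely many vectors $((z\,d/dz)^s\boldsymbol h)(\alpha^{q^k})$. These derivatives satisfy a block triangular system with the same nonzero singularities as $B$. Substitute $\zeta'z^{aq^k}$ for $z$ and take a power $q'$ of $q$ with $\zeta'^{q'}=\zeta'$.
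\end{proof}

\subsection{Orbits}
Fix pairs $(q_i,\alpha_i)$ and matrices $\Theta_i$ over $\M_{q_i,\alpha_i}$, $1\le i\le r$. For each class $c$, write the group generated by the $\alpha_i$, $i\in c$, as the product of a finite group and a free group $\Gamma_c$. Up to a root of unity, $\alpha_i$ is a positive power of a primitive element of $\Gamma_c$. Replacing $\alpha_i$ by this element affects neither $\kappa(\alpha_i)$ nor Definition \ref{def:ordered}. After applying Lemma \ref{lem:normal} and iterating the systems, we may therefore assume the following, for $i\in c$.
\begin{itemize}
\item We have $q_i=q_c$, and $\alpha_i$ is a primitive element of $\Gamma_c$.
\item There is a system $\f_i(z)=A_i(z)\f_i(z^{q_c})$ as in the lemma, with $\beta=\alpha_i$. The entries of $\Theta_i$ are polynomials over $\K$, of degree at most $D$, in the coordinates of $\f_i(\alpha_i)$.
\end{itemize}

We write $\Gamma=\bigoplus_c\Gamma_c$ additively, with the maximum norm attached to bases of the $\Gamma_c$. Let $\gamma_i\in\Gamma$ correspond to $\alpha_i$. The ring $\K[\Gamma]$ consists of Laurent polynomials, with monomials $u^\mu$, and we set $z_i=u^{\gamma_i}$. The \emph{support} of a vector of Laurent polynomials is the set of exponents occurring in it. The vector is \emph{primitive} if its coordinates are coprime.

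For a tuple $\bk=(k_c)$ of nonnegative integers, let $\sigma^\bk$ act on $\Gamma_c$ as multiplication by $q_c^{k_c}$. Let $u_\bk$ be the point of the torus at which $z_i=\alpha_i^{q_c^{k_c}}$ for all $i\in c$, and set
\[
Y_{i,\bk}=A_i(\alpha_i)A_i(\alpha_i^{q_c})\cdots A_i(\alpha_i^{q_c^{k_c-1}}).
\]
The entries of $Y_{i,\bk}$ have logarithmic height $O(q_c^{k_c})$. Replacing $\f_i(\alpha_i)$ by $Y\f_i(z)$ in $\Theta_i$ gives a matrix $g_i(Y,z)$, of degree at most $D$ in $Y$, such that
\begin{equation}\label{eq:g}
\Theta_i=g_i(Y_{i,\bk},\alpha_i^{q_c^{k_c}})\qquad\text{for all }\bk .
\end{equation}
Let $S$ be a finite set of places, containing the archimedean ones, such that all $\alpha_i$ are $S$-units.

\subsection{Levels}
Let $Q=\max_cq_c$, and for $l\in\N$ set $\bj(l)=(\lfloor l\log Q/\log q_c\rfloor)_c$. The differences $\bj(l+1)-\bj(l)$ have positive coordinates and take finitely many values.

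Fix a real sequence $T_n\to\infty$, and let $l_n=\lfloor\log T_n/\log Q\rfloor$. Fix also a nonprincipal ultrafilter on $\N$. Limits in $n$, and the words ``almost all $n$'', refer to it. Let ${}^*\K\subset{}^*\C$ be the fields of sequences, modulo equality for almost all $n$.

To work \emph{at level $l$} means the following. We take $\bk=\bj(l_n)-\bj(l)$, and let $u$ and $Y_i$ also denote the sequences $u_\bk$ and $Y_{i,\bk}$. For a vector $x$ over ${}^*\K$, we set
\[
\nu_v(x)=-\lim_nQ^{l-l_n}\log\|x_n\|_v,\qquad h(x)=\lim_nQ^{l-l_n}\log H(x_n),
\]
and $h(a)=h(1,a)$ for a scalar $a$. We put $\nu=\nu_{v_0}$, which also makes sense over ${}^*\C$, and $\lambda_v(\mu)=\nu_v(u^\mu)$, $\lambda=\lambda_{v_0}$. The $\nu_v$ satisfy the ultrametric inequality.

\emph{From now on, $O(1)$ denotes a quantity bounded independently of the level $l$, which is taken large.} On $\Gamma_c$, the linear form $\lambda_v$ equals $-t_c\log|\cdot|_v$, with $1/Q\le t_c\le Q$. Hence $\sum_{v\in S}\lambda_v=0$, and $\lambda(\gamma_i)$ lies between two positive constants. The function $h(u^\mu)=\sum_v\max(0,\lambda_v(\mu))$ is a seminorm in $\mu$, comparable to the norm on each $\Gamma_c$. The entries of $Y_i$ satisfy $h=O(1)$.

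\section{Consequences of the subspace theorem}\label{sec:subspace}

We use Evertse's theorem on sums of $S$-units \cite[Theorem 1]{Ev} in the following form. It follows on clearing denominators and taking the exponent $1/2$ in his admissibility condition.

\begin{lem}\label{lem:evertse}
Let $\sum_{j=1}^ma_j\varepsilon_j=0$, where $a_j\in\K^\times$, the $\varepsilon_j$ lie in a fixed finitely generated subgroup of $\K^\times$, and no proper subsum vanishes. Then $\log H(\varepsilon_1,\ldots,\varepsilon_m)\le C(1+\max_j\log H(a_j))$, where $C$ depends only on $\K$, $m$ and the subgroup.
\end{lem}

\begin{lem}\label{lem:units}
Fix $l$ and a nonzero $\mu\in\Gamma\otimes\Q$. If $\mu_n\in\Gamma$ stays at bounded distance from $\sigma^{\bj(l_n)-\bj(l)}\mu$, then $\lim_n\log H(u_{\boldsymbol0}^{\mu_n})/l_n=\infty$.
\end{lem}

\begin{proof}
Choose a homomorphism $\chi$ from the group generated by the $\alpha_i$ to $\Z$ which is nonzero on some component of $\mu$. We have $|\chi|=O(\log H)$. If the limit were finite, applying $\chi$ would give $\sum_ca_cq_c^{k_c}=b_n$ for almost all $n$. Here the $a_c$ are fixed rationals, not all zero, and the $b_n$ are rationals of size $O(l_n)$ with bounded denominators. Apply Lemma \ref{lem:evertse} to a minimal vanishing subsum containing a nonzero term $a_cq_c^{k_c}$. Then $q_c^{k_c}$, or some quotient $q_c^{k_c}/q_{c'}^{k_{c'}}$ with $c'\ne c$, has logarithmic height $O(\log l_n)$. This is impossible, since $q_c$ and $q_{c'}$ are multiplicatively independent.
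\end{proof}

By these two lemmas, the $u^\mu\in{}^*\K$ are linearly independent over $\K$. At each level we can thus identify the fraction field $\F$ of $\K[\Gamma]$ with a subfield of ${}^*\K$.

\begin{lem}\label{lem:schmidt}
Let $x\in{}^*\K^m$ have a coordinate equal to $1$, with $h(x)<\infty$. Let $U\ne0$ be a finite-dimensional $\K$-subspace of $\sum_j\K[\Gamma]x_j$, and let $\B_v$ be a basis of $U$ for each $v\in S$. Then
\[
\sum_{v\in S}\sum_{b\in\B_v}\bigl(\nu_v(b)-\nu_v(x)\bigr)\le h(x)\dim U .
\]
\end{lem}

\begin{proof}
Let $X=(X_n)$ be the vector formed by a basis of $U$, and $s=\dim U$. No fixed hyperplane contains almost all $X_n$. The subspace theorem \cite[Theorem 7.2.2]{BG} therefore gives, for each $\varepsilon>0$ and almost all $n$,
\[
\prod_{v\in S}\prod_{b\in\B_v}\frac{|b_n|_v}{\|X_n\|_v}\ge C\,H(X_n)^{-s-\varepsilon},
\]
with $C>0$ independent of $n$. The product $\prod_{v\notin S}\|X_n\|_v/\|x_n\|_v$ is bounded, and $h(X)<\infty$. Take logarithms, pass to the limit, and let $\varepsilon\to0$.
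\end{proof}

\begin{lem}\label{lem:two}
Let $e\in{}^*\K^m$ have a coordinate equal to $1$, with $h(e)<\infty$. Let $\Phi\in\K[\Gamma]^m$ be nonzero, with support $\Sigma$.
\begin{itemize}
\item[(a)] If the $e_j$ are linearly independent over $\F$, then $|\nu(e\cdot\Phi)-\min_\Sigma\lambda|\le m\,h(e)$.
\item[(b)] If $\Phi$ is primitive and spans the space of $\F$-linear relations between the $e_j$, then $h(u^{\mu-\mu'})\le m\,h(e)$ for all $\mu,\mu'\in\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
Let $B\subset\Gamma$ be a large cube and $B'=\{\mu:\mu+\Sigma\subset B\}$, so that $|B'|/|B|\to1$. Let $U$ be spanned by the monomials $u^\mu e_j$, $\mu\in B$. For $v\in S$, choose a vertex $\mu_v$ of the convex hull of $\Sigma$ at which $\lambda_v$ is minimal, and an index $j_v$ such that $u^{\mu_v}$ occurs in $\Phi_{j_v}$. The coefficients of the vectors $u^\mu\Phi$, $\mu\in B'$, in the positions $(\mu'+\mu_v,j_v)$, $\mu'\in B'$, form an invertible triangular matrix.

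In case (a), take all the monomials as $\B_v$ for $v\ne v_0$. At $v_0$, replace $u^{\mu+\mu_{v_0}}e_{j_{v_0}}$ by $u^\mu e\cdot\Phi$ for each $\mu\in B'$. As $\sum_v\lambda_v=0$, Lemma \ref{lem:schmidt} gives
\[
|B'|\bigl(\nu(e\cdot\Phi)-\nu(e)-\lambda(\mu_{v_0})\bigr)\le m|B|\,h(e).
\]
This yields the upper bound, because $\nu(e)\le0$. The lower bound follows from $\nu(e)\ge-h(e)$.

In case (b), the relations supported in $B$ are spanned by the $u^\mu\Phi$, $\mu\in B'$, since Newton polytopes add under multiplication. So we obtain a basis $\B_v$ by deleting the monomials $u^{\mu+\mu_v}e_{j_v}$, $\mu\in B'$. Lemma \ref{lem:schmidt} gives $-\sum_v\lambda_v(\mu_v)\le m\,h(e)$. Finally,
\[
h(u^{\mu-\mu'})=-\sum_v\min(\lambda_v(\mu),\lambda_v(\mu'))\le-\sum_v\lambda_v(\mu_v).\qedhere
\]
\end{proof}

\section{Relations along the orbits}\label{sec:relations}

Let $\A\subset{}^*\K$ be the $\F$-algebra generated by the entries of the $Y_i$. Let $\A_\delta$ be the $\F$-span of the monomials of degree at most $\delta$ in each $Y_i$. An element of $\K[\Gamma]$ or of $\A$, depending on the level, is called \emph{bounded} if it is a $\K$-linear combination of monomials in $u$ and the $Y_i$ whose exponents are $O(1)$. No condition is put on the coefficients.

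\begin{prop}\label{prop:bounded}
Fix $\delta$. For large $l$, the space of $\F$-linear relations between the monomials of degree at most $\delta$ in each $Y_i$ has constant dimension, and has a basis of vectors of bounded polynomials. The same holds for the monomials in a single $Y_i$, and the polynomials can then be taken in $\K[z_i]$.
\end{prop}

\begin{proof}
Let $e_\bk$ be the row of the $m$ monomials in question, evaluated at the $Y_{i,\bk}$. When $k_c$ increases by one, $e_\bk$ is multiplied on the right, up to a nonzero scalar, by $B_c(u_\bk)$. Here $B_c$ is a matrix over $\K[\Gamma_c]$ which is invertible at every $u_\bk$. The $B_c$ commute, as they act on different tensor factors. Define commuting operators by $\tau_cw=B_c\,\sigma_c(w)$, where $\sigma_c$ multiplies the exponents in $\Gamma_c$ by $q_c$. Let $\tau_{(l)}=\prod_c\tau_c^{j_c(l+1)-j_c(l)}$.

Let $F_l$ be the space of relations at level $l$. Since $\tau_{(l)}F_l\subset F_{l+1}$, its dimension is a constant $s$ for $l\ge l_0$. We may assume $s>0$. Let $\Phi_l$ be a primitive generator of $\bigwedge^sF_l$. Its contractions by coordinate covectors span $F_l$. So the first assertion follows once we show that the support of $\Phi_l$ has diameter $O(1)$.

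The operators $\sigma_c$ preserve primitivity. Hence we can normalize the $\Phi_l$ so that
\begin{equation}\label{eq:rec}
p_l\,\Phi_{l+1}=\tau_{(l)}\Phi_l,
\end{equation}
where $p_l$ divides the determinant of the matrix of $\tau_{(l)}$. We take $p_l$ in a fixed finite set. It is a product of elements of the rings $\K[\Gamma_c]$, and it vanishes at no $u_\bk$.

\smallskip\noindent\emph{First step: the number of terms is bounded.}
Choose a maximal $\F$-independent set of coordinates of $e$, containing $1$. Each other coordinate satisfies one primitive relation with these, and Lemma \ref{lem:two}(b) applies to that relation. The exterior product of these $s$ relations is a polynomial multiple of $\Phi_l$. It follows that $h(u^{\mu-\mu'})=O(1)$ for $\mu,\mu'$ in the support of $\Phi_l$. In particular, this support meets each coset of $\Gamma_c$ in $O(1)$ points.

By \eqref{eq:rec}, each coordinate of $\Phi_l$ is a sum of $O(1)$ products $\prod_c\varphi_c$, where $\varphi_c$ is a rational function of the variables of $\Gamma_c$. View such a coordinate as a polynomial in the variables outside $\Gamma_c$. Its coefficients span a subspace of $\K[\Gamma_c]$ of dimension $O(1)$, and each of them has $O(1)$ terms. So the projection of the support to each $\Gamma_c$ has $O(1)$ points. The support therefore has at most $N$ points, with $N$ independent of $l$.

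\smallskip\noindent\emph{Second step: clusters.}
Let $C\ge1$ bound the norms of the exponents in all $p_l$ and in the matrices of all $\tau_{(l)}$. Set $R=4C(N+1)$. A \emph{splitting} of $\Phi_l$ is a decomposition $\Phi_l=\sum_a\Psi_a$ into nonzero vectors whose supports are at mutual distance at least some $\Delta>R$. We claim that the $\tau_{(l)}\Psi_a/p_l$ then form a splitting of $\Phi_{l+1}$, with $\Delta$ replaced by $2\Delta-R$.

Indeed, the $\tau_{(l)}\Psi_a$ are nonzero, with supports at mutual distance at least $2\Delta-2C$. Join two points of the support of $\Phi_{l+1}$ when their distance is at most $2C$, and decompose $\Phi_{l+1}=\sum\Xi$ according to connected components. The products $p_l\Xi$ are nonzero, and have disjoint supports of diameter at most $2C(N+1)$. By \eqref{eq:rec}, each is part of a single $\tau_{(l)}\Psi_a$. So $\tau_{(l)}\Psi_a/p_l$ is a sum of some of the $\Xi$, and its support lies within $C(2N+1)$ of that of $\tau_{(l)}\Psi_a$. This proves the claim.

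Among all levels $l\ge l_0$, choose a splitting with the largest number of parts, say at level $l_1$. Let $\Phi_l=\sum_a\Psi_{a,l}$, $l\ge l_1$, be the splittings derived from it. By maximality, each $\Psi_{a,l}$ has support of diameter at most $RN$. Write $\Psi_{a,l}=u^{\mu_{a,l}}\Psi'_{a,l}$, with $\mu_{a,l}$ in the support. Then $\Psi'_{a,l}$ lies in a fixed finite-dimensional space, and $\Psi'_{a,l+1}$ is its image under one of finitely many linear maps. Hence its coefficients have logarithmic height $O(l)$.

\smallskip\noindent\emph{Third step: the clusters have rational positions.}
Let $\ord_\chi$ be the order with respect to one of the coordinates $\chi$ of $\Gamma_c$, and let $w$ be a nonzero vector. We have $\ord_\chi(\tau_{c'}w)=\ord_\chi w$ for $c'\ne c$, and $\ord_\chi(\tau_cw)=q_c\ord_\chi w+O(1)$. Thus $\ord_\chi(\tau_c^jw)=q_c^j\,o+O(1)$ for some real $o$. Take a nontrivial linear relation $\sum_kb_k\tau_c^kw=0$ over $\F$ and apply $\tau_c^j$. Two of the terms have the same order. Letting $j\to\infty$, we get $\ord_\chi b_k+q_c^ko=\ord_\chi b_{k'}+q_c^{k'}o$ for some $k\ne k'$. So $o$ is rational.

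Apply this to the $\Psi_{a,l_1}$, and note that the factors $p_l$ do not depend on $a$. We obtain $o_a\in\Gamma\otimes\Q$ such that
\begin{equation}\label{eq:pos}
\mu_{a,l}-\mu_{a',l}=\sigma^{\bj(l)-\bj(l_1)}(o_a-o_{a'})+O(1).
\end{equation}
The $o_a$ are distinct, because the distances between the parts tend to infinity.

\smallskip\noindent\emph{Fourth step: descent to $\bk=\boldsymbol0$.}
Let $\iota_e$ denote contraction by $e$. We have $\iota_e\Phi_{l_1}(u)=0$ at level $l_1$. For a given $n$, an identity of this form holds at one level if and only if its transform by $\tau_{(l)}/p_l$ holds at the next. For almost all $n$, we can therefore go down to $l=l_n$, where $\bk=\boldsymbol0$:
\[
\sum_au_{\boldsymbol0}^{\mu_{a,l_n}}\ \iota_{e_{\boldsymbol0}}\Psi'_{a,l_n}(u_{\boldsymbol0})=0 .
\]
The coordinates of the second factors have logarithmic height $O(l_n)$. By \eqref{eq:pos} and Lemmas \ref{lem:evertse} and \ref{lem:units}, each term vanishes for almost all $n$. Going back up, we get $\iota_e\Psi_{a,l}(u)=0$ at every level $l\ge l_1$. So all contractions of $\Psi_{a,l}$ by $s-1$ coordinate covectors lie in $F_l$, that is, $\Psi_{a,l}\in\bigwedge^sF_l$. Thus $\Psi_{a,l}$ is a polynomial multiple of $\Phi_l$, and the support of $\Phi_l$ has diameter at most $RN$.

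Finally, for the monomials in a single $Y_i$, the matrices and the $p_l$ involve only $z_i$. The cosets of $\Z\gamma_i$ meeting the support of $\Phi_{l+1}$ are then the images, under $\sigma^{\bj(l+1)-\bj(l)}$, of those meeting the support of $\Phi_l$. Two distinct cosets would drift apart, so there is only one.
\end{proof}

By Cramer's rule, we deduce the following statement, which we use freely.

\begin{coro}\label{cor:bounded}
The $\F$-linear relations between $O(1)$ bounded elements of $\A$ are spanned by vectors of bounded polynomials. In particular, the coordinates of a bounded element in an $\F$-independent family of $O(1)$ bounded elements are quotients of bounded polynomials.
\end{coro}

\section{A transference theorem}\label{sec:transfer}

Let $\Lambda_i$ be the ring of formal series $\sum c_\mu u^\mu$, $c_\mu\in\K$, supported in finitely many translates of $\N\gamma_1+\cdots+\N\gamma_i$. Thus $\Lambda_0=\K[\Gamma]$. These rings are integral domains, since $\lambda(\gamma_j)>0$. We regard $g_i=g_i(Y_i,z_i)$ as a matrix over $\A\otimes_{\K[\Gamma]}\Lambda_i$.

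A vector $y$ over this ring is \emph{tame over $\Lambda_i$} if it is a combination of $O(1)$ bounded elements, the coefficients being vectors over $\Lambda_i$. We can then write $py=\sum_\beta y_\beta\beta$, where $p\neq0$ is a bounded polynomial, the $y_\beta$ are vectors over $\Lambda_i$, and the $\beta$ are bounded and independent over $\F$. Let $\psi$ be a linear form on $\Gamma$, of norm $O(1)$, with $\psi(\gamma_j)\le0$ for $j\le i$. We let $\deg_\psi y$ be the largest value of $\psi$ on the supports of the $y_\beta$, and we set $\ord y=-\deg_{-\lambda}y$.

On $\Lambda_i$, the function $\deg_\psi$ is additive on products. Corollary \ref{cor:bounded} therefore shows that $\deg_\psi y$ is well defined up to $O(1)$, and that it changes by $O(1)$ when $y$ is multiplied by a nonzero bounded element of $\A$.

\begin{thm}[Transference]\label{thm:transfer}
Let $\Theta=\Theta_r\cdots\Theta_1$ have $M$ columns, and let $g=g_r\cdots g_1$. Let $1\le\omega<\omega(\Theta)$ and $\varepsilon>0$. One can choose $(T_n)$ and $\delta$ such that, at every large level $l$, there are a real number $L_0\ge Q^l$ and a nonzero vector $X=\sum_\beta X_\beta\beta$ with the following properties. The $\beta$ are $\F$-independent monomials of degree at most $\delta$ in each $Y_i$, the $X_\beta\in\K[\Gamma]^M$ are supported in $0\le\lambda\le(1+3\varepsilon)L_0+O(1)$, and
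\[
\ord(gX)\ge\omega L_0-O(1).
\]
\end{thm}

\begin{proof}
For each $n$, choose $x_n\in\K^M$ with $\|\Theta x_n\|_{v_0}<e^{-\omega n}\|x_n\|_{v_0}H(x_n)^{-\omega}$. Scale it so that a coordinate of largest modulus is $1$. Set $T_n=\log H(x_n)+n$, and at level $l$ set
\[
L_0=\lim_nQ^{l-l_n}T_n,\qquad L=(1+3\varepsilon)L_0,\qquad w=\omega L_0 .
\]
Then $\nu(x)=0$, $h(x)\le L_0$ and $\nu(\Theta x)\ge w$.

Choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
\bigl(1-\eta(1+3\varepsilon)/\varepsilon\bigr)(1+2\varepsilon)>1 .
\end{equation}
Let $\rho_\delta$ be the dimension of $\A_\delta$ at large levels. It grows at most polynomially with $\delta$. So we can fix $\delta\ge2D$ with $2M(\rho_\delta-\rho_{\delta-2D})\le\eta\rho_\delta$. Put $\rho=\rho_\delta$.

Take bases $1\in\B''\subset\B'\subset\B$ of $\A_{\delta-2D}\subset\A_{\delta-D}\subset\A_\delta$ consisting of monomials. Let $\U\subset\A_\delta^M$ be the set of vectors whose coordinates in $\B$ lie in $\K[\Gamma]$. Let $\tilde g$ be $g$ truncated to the exponents with $\lambda<w$. For a suitable bounded polynomial $p\ne0$, all the vectors
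\[
\ell=p\,\beta'\cdot(\text{a row of }\tilde g),\qquad\beta'\in\B',
\]
lie in $\U$. They are supported in $\lambda\ge-O(1)$. By \eqref{eq:g}, they satisfy $\nu(\ell\cdot x)\ge w-O(1)$.

Complete $\gamma_1$ to a basis of $\Gamma$. Let $P_R$ be the set of $\mu$ whose other coordinates are at most $R$ in absolute value, and let $n_R=(2R+1)^{{\rm rank}\,\Gamma-1}/\lambda(\gamma_1)$. For a half-open interval $I$, the set $P_R\cap\lambda^{-1}(I)$ has $(|I|+O(1))n_R$ points, and exactly $|I|n_R$ points if $|I|\in\N\lambda(\gamma_1)$. Let $\U(I)$ consist of the elements of $\U$ supported in this set.

Let $\mathbb S$ be the $\K$-span of those $u^\mu\ell$ that are supported in $P_R$ and have $\lambda(\mu)\ge L-w$. Then $\nu(y\cdot x)\ge L-O(1)$ for $y\in\mathbb S$. Let $\mathbb S_0$ be the image of $\mathbb S$ under truncation to $\U([0,L))$. We take $R$ large with respect to $l$.

\smallskip\noindent\emph{First step: $\mathbb S_0$ has codimension greater than $\eta\rho Ln_R$.}
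Suppose not. Choose $b\in\N\lambda(\gamma_1)$ with $b=\varepsilon L_0+O(1)$. For $j\in\N$, let $U_j=\U([0,jb))\cdot x\subset{}^*\K$.

An element of $\U([0,b))\cap\mathbb S_0$ is the truncation of some $y\in\mathbb S$. Deleting the terms of $y$ with $\lambda\ge L$ preserves the inequality $\nu(y\cdot x)\ge L-O(1)$. The terms that remain lie in $L-w-O(1)\le\lambda<b$. Now multiply by the power of $z_1$ with $\lambda=jb$. For all $j$ beyond some $j_0$, we find a subspace of $U_{j+1}/U_j$, of codimension at most $\eta\rho Ln_R$, which is represented by elements of $U_{j+1}$ with $\nu\ge jb+L-O(1)$.

Let $J$ be large. Choose a basis of $U_J$ consisting of monomials $u^\mu\beta x_k$ and adapted to the flag $(U_j)$. Use it at all $v\ne v_0$. At $v_0$, exchange as many monomials as possible for the elements just found, within each $U_{j+1}/U_j$. At most $(j_0Mb+J\eta L)\rho n_R$ monomials are kept, while $\dim U_J\ge Jb\rho n_R$.

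Apply Lemma \ref{lem:schmidt} to the vector $(\beta x_k)_{\beta\in\B,\,k\le M}$, for which $h\le L_0+O(1)$ and $\nu=O(1)$. Summed over $S$, a monomial that is kept contributes at least $0$, and an exchange contributes at least $L-b-O(1)$. Letting $J\to\infty$, we obtain
\[
(1-\eta L/b)(L-b-O(1))\le L_0+O(1).
\]
For large $l$, this contradicts \eqref{eq:eta}.

\smallskip\noindent\emph{Second step: construction of $X$.}
Consider the $\F$-linear forms $\chi$ on $\A_\delta^M$ whose coefficients, in the basis $\B$, are Laurent polynomials supported in $-(P_R\cap\lambda^{-1}[0,L))$. Taking the constant term of $\chi(y)$ identifies them with the dual of $\U([0,L))$. By the first step, those annihilating $\mathbb S_0$ form a $\K$-space of dimension greater than $\eta\rho Ln_R$.

Let $R_0$ be such that all the $\ell$ are supported in $P_{R_0}$. At the cost of $o(n_R)$ linear conditions as $R\to\infty$, we can require $\chi$ to be supported in $P_{R-2R_0}$. Then $\chi(\ell)$ is supported in $P_{R-R_0}$, and the definition of $\mathbb S$ gives
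\begin{equation}\label{eq:chi}
\chi(\ell)\text{ is supported in }\lambda>w-L,\quad\text{for every }\ell .
\end{equation}

There is a linear form $\varpi$ on $\A_{2\delta}$, with integer values on a basis of monomials, such that the pairing $\varpi(aa')$ is nondegenerate on $\A_{\delta-D}$. Indeed, $\A$ is a finitely generated domain of characteristic zero, so it has $|\B'|$ points over $\overline\F$ at which the matrix of values of $\B'$ is invertible. The sum of the evaluations at these points gives a nondegenerate pairing. So the Gram determinant is a nonzero polynomial in the values of $\varpi$, and it does not vanish at all integer points.

The map $X\mapsto(y\mapsto\varpi(y\cdot X))$ embeds $\A_{\delta-2D}^M$ in the dual of $\A_\delta^M$. Its image is defined by at most $\eta\rho/2$ linear equations, whose coefficients are bounded polynomials. Each equation imposes at most $(L+O(1))n_R+o(n_R)$ conditions on $\chi$. Hence some nonzero $\chi$ satisfying \eqref{eq:chi} comes from a vector $X$.

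Multiply $X$ and $\chi$ by a bounded polynomial so that the coordinates of $X$ in $\B''$ become Laurent polynomials. They are supported in $-L-O(1)\le\lambda\le O(1)$. The coordinates of $\tilde gX$ lie in $\A_{\delta-D}$. By \eqref{eq:chi} and nondegeneracy, $\ord(\tilde gX)\ge w-L-O(1)$. The same bound holds for $(g-\tilde g)X$. It remains to multiply $X$ by a power of $z_1$ with $\lambda=L+O(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}\label{sec:product}

We may assume that all $\omega(\Theta_i)$ are finite. Fix $\omega_i>\omega(\Theta_i)$ and set $\Omega_i=\kappa(\alpha_i)\omega_i$. We first treat one variable.

\begin{lem}\label{lem:one}
Let $y=\sum_\xi y_\xi\xi\ne0$, where the $\xi$ are $\F$-independent monomials in $Y_i$ of degree $O(1)$, and the $y_\xi$ are vectors of polynomials in $z_i$ supported in $0\le\lambda\le L$. Then $\ord(g_iy)\le\Omega_iL+O(1)$.
\end{lem}

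\begin{proof}
As a vector over ${}^*\K$, $y$ is nonzero. We have $|z_i|_{v_0}<1$ and $h(z_i)=\kappa(\alpha_i)\lambda(\gamma_i)$. Hence $h(y)$ and
\[
h(y)+\nu(y)=\lim_nQ^{l-l_n}\sum_{v\ne v_0}\log\|y_n\|_v
\]
are both at most $\kappa(\alpha_i)L+O(1)$. Since $\omega_i\ge1$, the definition of $\omega(\Theta_i)$ gives
\[
\nu(\Theta_iy)\le\nu(y)+\omega_ih(y)\le\Omega_iL+O(1).
\]
By Proposition \ref{prop:bounded}, a bounded nonzero multiple $p(z_i)g_iy$ is a combination of independent monomials in $Y_i$, whose coefficients are convergent series in $z_i$. This identity remains true on evaluation. So \eqref{eq:g} gives $\ord(g_iy)\le\nu(\Theta_iy)+O(1)$.
\end{proof}

Let $\theta_i$ and $\phi_c$ be as in Definition \ref{def:ordered}, and put $\theta_0=\theta_1-1$, $\theta_{r+1}=\theta_r+1$. Let $\phi$ be the linear form equal to $t_c\phi_c$ on $\Gamma_c$, and set
\[
\psi_i=\phi-\theta_i\lambda\qquad(0\le i\le r+1).
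\]
Then $\psi_i(\gamma_j)=(\theta_j-\theta_i)\lambda(\gamma_j)$, which is negative for $j<i$ and zero for $j=i$. For $0\le i\le r$ and $L\geq0$, say that $y$ has property $\mathrm P_i(L)$ if it is nonzero and tame over $\Lambda_i$, and
\[
\ord y\ge-O(1),\qquad\deg_{\psi_i}y-\deg_{\psi_{i+1}}y\le(\theta_{i+1}-\theta_i)L+O(1).
\]

\begin{lem}\label{lem:step}
If $y$ has property $\mathrm P_{i-1}(L)$, then $g_iy$ has property $\mathrm P_i(\Omega_iL)$.
\end{lem}

\begin{proof}
We first choose a basis adapted to $Y_i$. Let $\mathcal Y$ be a set of $m=O(1)$ monomials in $Y_1,\ldots,Y_r$, of degree $O(1)$, in terms of which $y$ is written. Let $\A^{(i)}_d$ be the $\F$-span of the monomials in $Y_i$ of degree at most $d$. Set $d_{m+1}=0$ and $d_s=md_{s+1}+D$. Call an $s$-element subset of $\mathcal Y$ \emph{free} if it satisfies no nontrivial linear relation with coefficients in $\A^{(i)}_{d_s}$. Let $\{\beta_1,\ldots,\beta_s\}$ be a maximal free subset.

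Every other $\beta\in\mathcal Y$ satisfies, together with the $\beta_k$, a relation with coefficients in $\A^{(i)}_{d_{s+1}}$ in which the coefficient of $\beta$ is nonzero. By Corollary \ref{cor:bounded}, the coefficients can be taken bounded. Multiply $y$ by the product of these nonzero coefficients, and by a bounded polynomial. This changes all degrees by $O(1)$. We may thus assume that
\[
y=\sum_{k=1}^s\beta_k\sum_\xi y_{k,\xi}\,\xi,
\]
where the $y_{k,\xi}$ are vectors over $\Lambda_{i-1}$ and $\xi$ runs over a basis of monomials of $\A^{(i)}_{d_s-D}$. Extend this to a basis of monomials $\xi'$ of $\A^{(i)}_{d_s}$. The $\beta_k\xi'$ are independent over $\F$, and we compute degrees in this family.

By Proposition \ref{prop:bounded}, there is a bounded nonzero $p\in\K[z_i]$ such that each $pg_i\xi$ is a combination of the $\xi'$ with coefficients in $\K[[z_i]]$. So multiplication by $pg_i$ acts separately on each index $k$ and each coset of $\Z\gamma_i$ in $\Gamma$. It does not decrease $\ord$ and does not increase $\deg_{\psi_i}$.

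Choose $k$ and a coset containing an exponent at which $\deg_{\psi_i}y$ is attained. Let $y^*$ be the corresponding part of $\sum_\xi y_{k,\xi}\xi$. The form $\psi_i$ is constant on the coset. Every exponent $\mu$ of $y^*$ therefore satisfies $\lambda(\mu)\ge-O(1)$ and
\[
(\theta_i-\theta_{i-1})\lambda(\mu)=\psi_{i-1}(\mu)-\psi_i(\mu)\le(\theta_i-\theta_{i-1})L+O(1).
\]
Up to a monomial with $\lambda=O(1)$, the vector $y^*$ is thus as in Lemma \ref{lem:one}, with $L+O(1)$ in place of $L$. Consequently, $pg_iy$ has an exponent $\mu$ in this coset with $\lambda(\mu)\le\Omega_iL+O(1)$. It follows that
\[
\deg_{\psi_{i+1}}(pg_iy)\ge\psi_i(\mu)-(\theta_{i+1}-\theta_i)\lambda(\mu)\ge\deg_{\psi_i}(pg_iy)-(\theta_{i+1}-\theta_i)\Omega_iL-O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Suppose that $1\le\omega<\omega(\Theta_r\cdots\Theta_1)$, and let $\varepsilon>0$. The vector $X$ of Theorem \ref{thm:transfer} has property $\mathrm P_0(L)$, with $L=(1+3\varepsilon)L_0$. By Lemma \ref{lem:step}, $gX$ has property $\mathrm P_r(\Omega_1\cdots\Omega_rL)$. Since $\psi_r=\psi_{r+1}+\lambda$, we get
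\[
\omega L_0-O(1)\le\ord(gX)\le\deg_{\psi_r}(gX)-\deg_{\psi_{r+1}}(gX)+O(1)\le\Omega_1\cdots\Omega_rL+O(1).
\]
Divide by $L_0$ and let $l\to\infty$. Then let $\varepsilon\to0$ and $\omega_i\to\omega(\Theta_i)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:measure}}\label{sec:final}

It remains to bound the exponents attached to a single pair. We need two published results.

The first is the dynamical Mordell--Lang theorem of Ghioca and Xie \cite[Theorem 1.2]{GX}, for maps $(z,y)\mapsto(\varphi(z),A(z)y)$ with $\varphi$ a rational function of degree at least $2$ and $A$ a matrix of rational functions. It says that the times at which a well-defined orbit meets a subvariety form the union of a finite set and finitely many arithmetic progressions.

The second is the following special case of Philippon's criterion \cite[Th\'eor\`eme 2.11]{Ph}. The upper bound in its hypothesis ensures that $P_s$ has no zero within $\exp(-O(b\varrho^s))$ of $\bxi$.

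\begin{lem}\label{lem:philippon}
Let $\bxi\in\C^m$, let $t$ be the transcendence degree of $\K(\bxi)$, and let $\varrho>1$. There is $C=C(\K,\bxi,\varrho)$ with the following property. Let $a,b>0$ and $d\ge1$. Suppose that for every large integer $s$ there is a polynomial $P_s$ over $\K$, of degree at most $d$ and logarithmic height at most $a\varrho^s$, such that
\[
b\varrho^s\le-\log\bigl(|P_s(\bxi)|_{v_0}/\|P_s\|_{v_0}\bigr)\le2b\varrho^s .
\]
Then $b\le Cd^{\,t}a$.
\end{lem}

\begin{prop}\label{prop:single}
Let $\bxi$ be a finite tuple in $\M_{q,\alpha}$, of transcendence degree $t$. Let $V_d$ be the $\K$-span of the monomials of degree at most $d$ in $\bxi$. Then $\omega(V_d)\le Cd^{\,t}$ for all $d\ge1$, with $C$ independent of $d$.
\end{prop}

\begin{proof}
We use Section \ref{sec:notation} with $r=1$ and with a system that does not depend on $d$. The points $(z_k,Y_k)$, where $z_k=\alpha^{q^k}$, form an orbit of the map $(z,Y)\mapsto(z^q,YA(z))$. Take a Zariski closed set that is minimal among those containing infinitely many of these points. By the theorem of Ghioca and Xie, it contains $(z_k,Y_k)$ for all large $k$ in a residue class modulo some $N_0$. By minimality, a polynomial that vanishes for infinitely many $k$ in this class vanishes for all large $k$ in it. Composing with iterates of the map shows that the same holds for every residue class modulo $N_0$.

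Let $\Theta$ be a row of monomials in $\bxi$ forming a basis of $V_d$, and suppose that $3\le\omega<\omega(\Theta)$. Take $X$ from Theorem \ref{thm:transfer}, with $\varepsilon=1/3$. Let $\mathcal P$ be the residue class modulo $N_0$ containing $l_n-l$ for almost all $n$. The linear relations over $\K(z)$ between monomials in $Y$ are then the same along every sequence tending to infinity in $\mathcal P$.

For large $k\in\mathcal P$, the vector $x_k=X(z_k,Y_k)$ is therefore nonzero. So $\Theta x_k\ne0$, and $\Theta x_k$ is the value of the formal expression $gX$, which is thus nonzero. Apply Lemma \ref{lem:two}(a), along arbitrary sequences in $\mathcal P$, to the coordinates of $X$ and to a long truncation of $gX$. For all large $k\in\mathcal P$, we get
\[
-q^{-k}\log\|x_k\|_{v_0}=\ord X+O(1),\qquad-q^{-k}\log|\Theta x_k|_{v_0}=\ord(gX)+O(1).
\]
Moreover, $q^{-k}\log H(x_k)\le2\kappa(\alpha)L_0+O(1)$, and $\ord(gX)-\ord X\ge(\omega-2)L_0-O(1)$.

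Fix a large $l$, and apply Lemma \ref{lem:philippon} with $\varrho=q^{N_0}$ to the polynomials whose coefficients are the $x_k$. This gives $\omega-2\le C'd^{\,t}$, with $C'$ independent of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $\omega(V_i)$ is finite by Proposition \ref{prop:single}, since passing to a subspace does not increase the exponent. Number the pairs so that they are well ordered. Let $\Theta_i^0$ be a row formed by a basis of $V_i$. Then $\Theta_1^0\otimes\cdots\otimes\Theta_r^0=\Theta_r\cdots\Theta_1$, where $\Theta_i$ is the tensor product of $\Theta_i^0$ with an identity matrix. By considering the block of $x$ with the largest norm at $v_0$, we see that $\omega(\Theta_i)\le\omega(V_i)$. Theorem \ref{thm:product} now bounds the exponent of $\Theta_1^0\otimes\cdots\otimes\Theta_r^0$ as required. This exponent being finite, the entries of that row are linearly independent over $\K$.
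\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Choose $\K$ containing all the points and the coefficients of all the functions. By Lemma \ref{lem:normal}, values attached to equivalent pairs lie in a common algebra $\M_{q,\alpha}$. So we can write $\bxi=(\bxi_1,\ldots,\bxi_r)$, where $\bxi_i$ lies in $\M_{q_i,\alpha_i}$ and the pairs are pairwise inequivalent. Let $t_i$ be the transcendence degree of $\K(\bxi_i)$. Theorem \ref{thm:main} gives $\K[\bxi]\cong\bigotimes_i\K[\bxi_i]$, whence $t=\sum t_i$.

Let $V_i$ be spanned by the monomials of degree at most $d_i\ge1$ in $\bxi_i$, and let $\Theta$ be a row formed by a basis of $V_1\cdots V_r$. By Theorem \ref{thm:main} and Proposition \ref{prop:single}, $\omega(\Theta)\le C\prod_id_i^{\,t_i}$. If $P$ has degree at most $d_i$ in the $i$th group of variables, then $P(\bxi)=\Theta x$, where $x$ is a fixed $\K$-linear function of the coefficients of $P$. If $P(\bxi)\ne0$, then $x\ne0$. In that case $H(x)$ and $1/\|x\|_{v_0}$ are at most $H(P)$ times a constant depending on the $d_i$. The result follows, because $|\cdot|_{v_0}$ is a fixed positive power of the modulus.
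\end{proof}

\appendix
\section{Automatic numbers in independent bases}

We take $\K=\Q$. A real number whose expansion in base $b$ is generated by a finite automaton lies in $\M_{q,1/b}$ for some $q$ \cite{Co}. It is rational or transcendental \cite{AB}. For transcendental $\xi$, Mahler's exponent $w_d(\xi)$ is $\omega(1,\xi,\ldots,\xi^d)-1$. The number $\xi$ is an $S$-number if $w_d(\xi)=O(d)$.

\begin{coro}\label{cor:sum}
Let $b_1,\ldots,b_r\ge2$ be multiplicatively independent integers, and let $\xi_i$ be an irrational number that is automatic in base $b_i$. Let $\eta$ be $\xi_1+\cdots+\xi_r$ or $\xi_1\cdots\xi_r$. Then
\[
w_d(\eta)\le\min_iw_d(\xi_i)\qquad\text{for all }d\ge1 .
\]
If the $b_i$ are only pairwise independent, the same holds with the maximum in place of the minimum. In both cases $\eta$ is an $S$-number.
\end{coro}

\begin{proof}
Take a well-ordered numbering. In the first case, any index can be placed last. For $i<r$, let $\Theta_i$ be the matrix of $P(X)\mapsto P(X+\xi_i)$, respectively $P(X)\mapsto P(\xi_iX)$, on polynomials of degree at most $d$. It is invertible, so $\omega(\Theta_i)=1$. Let $\Theta_r=(1,\xi_r,\ldots,\xi_r^d)$. Then $\Theta_r\cdots\Theta_1=(1,\eta,\ldots,\eta^d)$. Apply Theorem \ref{thm:product} and Proposition \ref{prop:single}.
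\end{proof}

Let $\tau_b$ be the number whose digits in base $b$ form the Thue--Morse sequence. Bugeaud \cite{Bu} proved that its irrationality exponent is $2$ for every $b\ge2$. By Corollary \ref{cor:sum}, the number $\tau_2+\xi$ has irrationality exponent $2$ whenever $\xi$ is automatic in base $10$, however well $\xi$ itself is approximable. Theorem \ref{thm:main}, applied to $V_i=\Q+\Q\tau_{b_i}$, gives the following exact result.

\begin{coro}
Let $b_1,\ldots,b_r\ge2$ be pairwise multiplicatively independent integers, and let $\varepsilon>0$. There is $C>0$ such that every nonzero integer polynomial $P$, of degree at most one in each variable, satisfies
\[
|P(\tau_{b_1},\ldots,\tau_{b_r})|\ge C\,H(P)^{-(2^r-1)-\varepsilon}.
\]
By Dirichlet's theorem, the exponent $2^r-1$ is the best possible.
\end{coro}

\end{document}
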